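# The braided monoidal 2-category of 2-representations of a semisimple Lie algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak g$ be a finite-dimensional semisimple Lie algebra. We construct the tensor product of arbitrary stable 2-representations of the categorified quantum group of $\mathfrak g$ with finitely many weights. We prove that it is braided, with all higher coherences. For simple factors it recovers the categories of Webster and of Sartori–Stroppel.

## 1. Introduction

Sartori and Stroppel [SS] categorify tensor products of simple $\mathfrak{sl}_k$-modules by gluing outer tensor products of categories along parabolic induction. They ask how this gluing should work in general. Behind the question lies the expectation, going back to Crane–Frenkel [CF] and Rouquier [R], that 2-representations form a braided monoidal 2-category.

**Previous results.**

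* Webster [W] categorified tensor products of simple modules in all types and constructed braiding functors for them. Losev–Webster [LW] proved that these categories are unique. They are defined directly, rather than by an operation on 2-representations.
* Rouquier has announced an ∞-categorical tensor product; see the account in [McM]. Cases worked out include $\mathfrak{gl}(1|1)^+$ [MR], and $\mathfrak{sl}_2$ with one factor the vector representation [McM, ER]. A symplectic construction of a monoidal structure for the positive half of $\mathfrak g$ is announced in [SZ] and [A, §9.10].
* Liu, Mazel-Gee, Reutter, Stroppel and Wedrich [LMRSW] constructed a braided monoidal $(\infty,2)$-category of type A Soergel bimodules.

To my knowledge, a braiding on general 2-representations has not been constructed before, even for $\mathfrak{sl}_2$.

**The result.** Fix an algebraically closed field $\Bbbk$. Let $\mathcal U$ be the Khovanov–Lauda–Rouquier 2-category of $\mathfrak g$. For a finite set $\Lambda$ of weights, let $\mathcal U_\Lambda$ be its quotient by all $1_\lambda$ with $\lambda\notin\Lambda$. Put
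$$2\mathrm{Rep}(\mathfrak g)=\operatorname{colim}_\Lambda \mathrm{Mod}(\mathcal U_\Lambda),$$
with modules taken in graded $\Bbbk$-linear presentable stable ∞-categories. Every additive 2-representation with finitely many weights gives an object, by passing to its derived category of modules.

**Theorem.** *The $(\infty,2)$-category $2\mathrm{Rep}(\mathfrak g)$ has a braided monoidal, that is $\mathbb E_2$, structure with the following properties.*

1. *There are natural fully faithful functors $\Delta:V_\lambda\boxtimes W_\mu\to(V\otimes W)_{\lambda+\mu}$ whose images form a semiorthogonal decomposition. Up to grading shifts, there are natural triangles*
$$\Delta(v,F_iw)\to F_i\Delta(v,w)\to\Delta(F_iv,w),$$
$$\Delta(E_iv,w)\to E_i\Delta(v,w)\to\Delta(v,E_iw).$$
2. *The braiding sends $\Delta(v,w)$ to the costandard object $\nabla(w,v)$, up to the grading shift $(\lambda,\mu)$.*
3. *Let $L(\lambda)$ be the derived category of the cyclotomic KLR algebra. Then $L(\lambda_1)\otimes\cdots\otimes L(\lambda_n)$ is the derived category of a finite-dimensional graded algebra. Its modules form a tensor product categorification in the sense of [LW], with the factors read in reverse order. They are therefore equivalent to Webster's category and, for $\mathfrak{sl}_k$ over $\mathbb C$, to that of [SS].*

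Duals are not treated here, and I do not compare the product with the announced constructions.

**Method.** The product is defined by two generating maps and their relations (§3). The braiding comes from showing that costandard objects satisfy the same relations with the factors exchanged (§5). Negative Ext groups vanish in the universal examples, which reduces coherence to the pentagon and hexagons (§7).

Several ideas are borrowed. Obtaining the diagonal action as a cone is Rouquier's idea. Lemma 3 abstracts a construction of Kang–Kashiwara [KK]. The role of costandard objects comes from [W], the generating series from [BSW], and the use of truncatedness for coherence from [LMRSW].

## 2. Preliminaries

Let $X$ be the weight lattice, and let $\alpha_i,h_i$ ($i\in I$) be the simple roots and coroots. Everything is $\mathbb Q$-graded. All maps are homogeneous, and grading shifts are mostly suppressed.

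### 2.1 The KLR category

The 2-category $\mathcal F$ has objects $X$ and 1-morphisms $F_a=F_{i_1}\cdots F_{i_n}$ for words $a$ in $I$. Here $F_i$ lowers weights by $\alpha_i$. The 2-morphisms are generated by $x:F_i\to F_i$ and $\tau:F_iF_j\to F_jF_i$, subject to the KLR relations. Numbering strands from the left,
$$\tau x_1-x_2\tau=x_1\tau-\tau x_2=\delta_{ij},\qquad \tau^2=Q_{ij}(x_1,x_2).$$
The braid relation holds except on $F_iF_jF_i$ with $i\ne j$, where its error is a polynomial in the dots.

Write $H(a,b)=\operatorname{Hom}(F_a,F_b)$. The symbol $\otimes_z$ denotes tensor product over the KLR algebras acting on a word $z$. Let $\sigma_{a,z}:F_aF_z\to F_zF_a$ cross the two blocks of strands. We use three facts.

**(K1)** $H(a,bz)$ and $H(bz,a)$ are projective in $(b,z)$, and have the usual Mackey filtrations [KL].

**(K2)** For $z,z'$ of equal length, let $N\subset H(az,z'a')$ be spanned by the composites $(F_{z'}g)(hF_l)(F_af)$ with $f:F_z\to F_{z''}F_l$. Modulo $N$, the map $\sigma_{a,z}$ is natural in $a$ and $z$. It identifies $H(az,z'a')/N$ with $H(a,a')\otimes H(z,z')$. This is the top Mackey quotient.

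**(K3)** Each KLR algebra is a perfect bimodule over itself. Indeed, it is finite over a graded central polynomial ring and, in finite type, has finite global dimension [McN]. The same then holds for its enveloping algebra.

Put $\Omega_{ji}(t,x)=Q_{ji}(t,x)$ for $i\neq j$, and $\Omega_{ii}=-(t-x)^{-2}$. All series are expanded in $t^{-1}$. Choose characters $\chi_j:X\to\Bbbk^\times$ such that $\chi_j(-\alpha_i)$ is the leading coefficient of $\Omega_{ji}$ in $t$.

### 2.2 The full 2-category

Suppose $F_i$ has a right adjoint $E_i$, with unit $\eta$ and counit $\varepsilon$. Define
$$B_{ij}=F_jE_i\oplus\delta_{ij}1[x],\qquad \rho_{ij}:B_{ij}\to E_iF_j,\qquad \gamma:B_{ii}\to1((t^{-1})).$$
The components of $\rho$ are the mate of $\tau$ and the maps $x^n\eta$. The components of $\gamma$ are $\varepsilon(t-x)^{-1}$ and $x^n\mapsto t^n$.

Let $x$ act on $B_{ij}$ by multiplication on $1[x]$ and by $(F_jx,\delta_{ij}\varepsilon)$ on $F_jE_i$. Then $\rho$ intertwines this action with the dot on $E_i$, and $\gamma x=t\gamma$.

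The 2-category $\mathcal U$ is obtained from $\mathcal F$ by adjoining the $E_i$ and inverting $\rho_{ij}$ for $i\ne j$, together with
$$(\rho_{ii},\gamma_{\ge\ell}):B_{ii}1_\lambda\to E_iF_i1_\lambda\oplus t^\ell1_\lambda[t],\qquad \ell=\langle h_i,\lambda\rangle.$$
Here $\gamma_{\ge \ell}$ keeps the powers $t^n$ with $n\geq\ell$. Cancelling the summands $x^n$ with $n\ge\max(\ell,0)$ gives Rouquier's presentation [R, B], with $E$ and $F$ interchanged.

**(U1)** The map $\rho_{ii}$ is split surjective. Its kernel is $1[x]\kappa_i$, for the unique $\kappa_i$ in the kernel satisfying
$$O_i(t):=\gamma\kappa_i=\chi_i(\lambda)t^\ell+\text{lower terms}.$$
This is immediate from the presentation.

**(U2)** Let $s$ be the section of $\rho_{ii}$ with $\gamma_{\ge\ell}s=0$. Let $\varepsilon':E_iF_i\to1$ be the coefficient of $t^{\ell-1}$ in $\gamma s$. Then $\varepsilon'$ is the counit of an adjunction $E_i\dashv F_i$. This is Brundan's second adjunction [B, §1]. Applying $\gamma_{\ge\ell}$ shows that $xs-sx=\chi_i(\lambda)^{-1}\kappa_i\varepsilon'$.

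**(U3)** The algebras $\operatorname{End}(1_\lambda)$ and $\operatorname{End}(F_i1_\lambda)$ are nonnegatively graded, and their degree zero parts are spanned by the identity [KL, III].

Call $\lambda$ *top* if $E_i1_\lambda=0$ in $\mathcal U_\Lambda$ for all $i$. Since $\Lambda$ is finite, every weight is reached from a top weight by a chain of nonzero 1-morphisms $F_i1_\mu$.

### 2.3 Stable categories

Unless called ordinary or abelian, categories are presentable, stable and linear over graded complexes, and functors preserve colimits. We write $\boxtimes$ for their tensor product [Lu, §4.8] and $\operatorname{Hom}$ for derived Hom. For an ordinary category $\mathcal G$, let $D(\mathcal G)$ be the derived category of contravariant modules. Put $A=D(\mathcal F)$ and $S=S_\Lambda=D(\mathcal U_\Lambda)$. Both are monoidal.

Within a class of objects without negative Ext, triangles are kernel–cokernel pairs. We call them exact sequences.

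**Lemma 1.** *Let $\mathcal G$ be an ordinary category with several commuting $\mathcal F$-actions. Let $Y$ be a stable category with the same actions, and $\mathcal Y\subset Y$ an invariant class without negative Ext. Then the equivariant functors $D(\mathcal G)\to Y$ sending $\mathcal G$ into $\mathcal Y$ have no negative Ext. They form the ordinary category of equivariant functors from $\mathcal G$ to the homotopy category of $\mathcal Y$.*

*Proof.* The Hom complexes of $\mathcal G$ and $\mathcal F$ lie in degree zero. Equivariant functors therefore factor uniquely through the connective covers of the Hom complexes of $\mathcal Y$, which are their $H^0$. Natural transformations $G\to G'$ are computed by a totalization of products of complexes $\operatorname{Hom}(Gy,G'y')$, so have no negative cohomology. ∎

Functors out of a Verdier quotient form a full subcategory, so the lemma also applies to quotients of $D(\mathcal G)$.

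**Lemma 2.** *Consider $(A,S^{\boxtimes n})$-bimodules with left weights in a finite set $\Lambda'$. Suppose the $E_i$ preserve colimits, the maps defining $\mathcal U$ are invertible, and words in the $E_i,F_i$ have no negative Ext as right-linear endofunctors. Then the left action extends to $S_{\Lambda'}$. The forgetful map from the space of these extended bimodules is fully faithful.*

*Proof.* The $E_i$ are right-linear because all 1-morphisms of $\mathcal U$ have both adjoints. The words span an ordinary 2-category. Now use the presentation of $\mathcal U_{\Lambda'}$ and the uniqueness of adjoints. ∎

## 3. The tensor product

### 3.1 Crossings and seams

A *crossing* on an object $y$ of an $\mathcal F$-bimodule is a family $c_i:yF_i\to F_iy$ whose iterates $c_z:yF_z\to F_zy$ are natural in $z$.

Now suppose there are three commuting actions: a left action $F$ and right actions $F',F''$. A *seam* on $y$ consists of maps
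$$yF_i''\xrightarrow{c_i}F_iy\xrightarrow{d_i}yF_i'$$
such that the iterates $c_z,d_z$ are natural in $z$, $d_ic_i=0$, and
$$(F_jd_i)\,\tau\,(F_ic_j)=(c_jF_i')(d_iF_j'').\tag{1}$$
Iterating gives
$$(F_zd_a)\,\sigma_{a,z}\,(F_ac_z)=(c_zF_a')(d_aF_z'').\tag{2}$$

**Lemma 3.** *Let $\mathcal A$ be a cocomplete abelian $\mathcal F$-bimodule whose actions preserve colimits. Let $Z$ be its category of objects with a crossing. For $y\in Z$, let $y_a$ be the quotient of $F_ay$ by the images of all $g\circ F_bc_l$ with $g\in H(bl,a)$.*

*Then $\sigma_{a,z}\circ F_ac_z$ induces a crossing on $y_a$, and $y\mapsto y_a$ is a left $\mathcal F$-action on $Z$. The maps $yF_i\to F_iy\to y_i$ form a seam on the forgetful functor $Z\to\mathcal A$.*

*Proof.* By naturality of $c_z$, an element of $N$ composed with $F_ac_z$ vanishes in $F_{z'}y_{a'}$. By (K2), the map $F_ayF_z\to F_zy_a$ is therefore natural in $a$ and $z$.

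To see that it descends to $y_aF_z$, it suffices to take $a=bl$ and $z=j$, and to precompose with $F_bc_l$. The result vanishes because $\tau c_{lj}=c_{jl}\tau$ factors through $F_jc_l$.

Apply (K2) to $H(bl,ia)$. Among the relations defining $y_{ia}$, those from $N$ define $F_iy_a$. The remaining ones kill the image of the crossing of $y_a$. Thus $y_{ia}=(y_a)_i$ as quotients of $F_{ia}y$. The crossings agree by multiplicativity of $\sigma$, and the seam relations hold by construction. ∎

### 3.2 The coproduct

Let $\mathcal S$ be the ordinary category with three actions freely generated by a family of objects $*=*_{\lambda,\mu}$ with a seam. The object $*_{\lambda,\mu}$ has left weight $\lambda+\mu$ and right weights $(\lambda,\mu)$. Set $\deg c_i=(\alpha_i,\lambda)$ and $\deg d_i=0$.

Let $P$ be the quotient of $D(\mathcal S)$ by all translates of the complexes $*F_i''\to F_i*\to *F_i'$. For $A$-modules $V,W$, define
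$$V\otimes W=P\boxtimes_{A\boxtimes A}(V\boxtimes W),\qquad \Delta(v,w)=*\boxtimes v\boxtimes w.$$
We call the objects $\Delta(v,w)$ *standard*.

Turning diagrams upside down exchanges $c$ with $d$ and $F'$ with $F''$. Up to regrading, passing to opposite categories of compact objects therefore reverses tensor products. We call this symmetry the *mirror*.

To compute $P$, let $\mathcal W$ be an ordinary $\mathcal F$-module. Define $\mathcal D_{\mathcal W}$ to have objects $(a|w)$ and morphisms
$$\operatorname{Hom}((a|w),(a'|w'))=H(az,a')\otimes_z\mathcal W(w,F_zw').\tag{3}$$
Thus strands may cross the bar in one direction only. The category $\mathcal D=\mathcal D_{\mathcal F}$ is the free bimodule on an object $*=(\emptyset|\emptyset)$ with a crossing.

For a $\mathcal D$-module $M$, (K1) gives
$$\begin{gathered}(MF_i)(a|b)=H(b,zi)\otimes_zM(a|z),\\ 0\to H(a,iz)\otimes_zM(z|b)\to(F_iM)(a|b)\to H(b,iz)\otimes_zM(a|z)\to0.\end{gathered}\tag{4}$$
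These are checked on representables and extend by flatness. In particular, both actions are exact.

**Proposition 4.** *There is an equivalence $P\simeq D(\mathcal D)$ sending $F_a*F_z'F_b''$ to $F_a*_zF_b$.*

*Proof.* The module $*_z$ has value $H(a,z)$ at $(a|\emptyset)$ and vanishes elsewhere. By (4), the sequence
$$0\to *_zF_i\to F_i*_z\to *_{iz}\to0$$
is exact. Lemma 3 gives a functor from $\mathcal S$ to $\mathcal D$-modules with the stated values.

For $y\in\mathcal D$, composition with $d_z$ gives a map
$$\mathcal D(y,(az|b))\to\mathcal S(y,F_a*F_z'F_b'').$$
These maps are surjective, because their images are closed under composition with every generator of $\mathcal S$. For the generator $c$, use (2). They also kill the relations defining $*_z$, since $d_z$ is natural and $dc=0$. Hence $\mathcal S(y,F_a*F_z'F_b'')=(F_a*_zF_b)(y)$.

So $\mathcal D$ is a full subcategory of $\mathcal S$, and the complexes we kill are right orthogonal to it. Thus $D(\mathcal D)\to P$ is fully faithful. Its image generates, by induction on the length of $z$. ∎

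By construction there are triangles
$$\Delta(v,F_iw)\to F_i\Delta(v,w)\to\Delta(F_iv,w).\tag{5}$$

**Proposition 5.** *The functors $\Delta_{\lambda\mu}:V_\lambda\boxtimes W_\mu\to V\otimes W$ are fully faithful, and their images generate. Moreover $\operatorname{Hom}(\Delta_{\lambda'\mu'},\Delta_{\lambda\mu})=0$ unless $\lambda'\le\lambda$.*

*Proof.* First take $V=W=A$. The standard object $*_zF_b$ has value $H(a,z)\otimes H(b',b)$ at $(a|b')$. The kernel of $(z|b)\to *_zF_b$ is filtered by standard objects with larger first weight. Descending induction on that weight proves the claims.

For an upper set of weights $\Gamma$, the standard objects with $\lambda\in\Gamma$ and those with $\lambda\notin\Gamma$ give a semiorthogonal decomposition of $P$. Both parts are compactly generated right $A\boxtimes A$-submodules. The projections are therefore linear and preserve colimits, so these decompositions survive base change. The piece indexed by $(\lambda,\mu)$ is $1_\lambda A\boxtimes1_\mu A$, whose base change is $V_\lambda\boxtimes W_\mu$. ∎

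If one factor is the trivial module $\mathbf1$, there is one piece in each weight. Then $\Delta$, together with $c$ or $d$, gives the unit equivalences.

We shall calculate only with iterated products of $A$ and $S$. They are sums of compactly generated modules whose weights are bounded above, so the decomposition is finite in each weight of each summand.

Let $\Phi$ be the right adjoint of $\Delta$. It preserves colimits and is conservative. Let $\Psi:V\otimes W\to V\boxtimes W$ be the sum of the projections, and let $\nabla$ be its right adjoint. We call the objects $\nabla(v,w)$ *costandard*. The following are formal consequences of Proposition 5.

* $\Psi\Delta=\mathrm{id}=\Phi\nabla$, and each $\nabla_{\lambda\mu}$ is fully faithful.
* There is a canonical map $\pi:\Delta\to\nabla$. Its cone is built from standard objects of smaller first weight.
* Every $y$ is filtered by the objects $\nabla(\Phi_{\lambda\mu}y)$, with smaller $\lambda$ giving subobjects.

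Taking right adjoints in (5) gives triangles
$$E_i'\Phi\to\Phi E_i\to E_i''\Phi,\qquad \nabla(v,E_iw)\to E_i\nabla(v,w)\to\nabla(E_iv,w).\tag{6}$$
Primes indicate the factor on which a functor acts.

**Lemma 6.** *Let $W=D(\mathcal W)$ and $Y=A\otimes W$.*

(a) *We have $Y=D(\mathcal D_{\mathcal W})$, with $(a|w)=F_a\Delta(1,w)$. The module $\Delta(F_z,w)$ has value $H(a,z)\otimes\mathcal W(w',w)$ at $(a|w')$.*

(b) *Every $\rho_{ij}$ is invertible on $Y$, and $E_i\Delta(M,w)=\Delta(E_iM,w)$. The functor $\Phi_\emptyset:y\mapsto y(\emptyset|-)$ is $\mathcal F$-equivariant via $c$.*

(c) *The functor $F_i'$ is t-exact, and $\operatorname{Hom}(y',yF_i')\cong\operatorname{Hom}_{\Bbbk[x]}(E_iy',y[x])$.*

*Proof.* (a) Restriction $D(\mathcal D)\to A\boxtimes A$ is right adjoint to $F_a\boxtimes F_b\mapsto(a|b)$. By (4) it is linear in the second input. The adjunction thus survives base change to $W$, which gives both formulas. By (K1), the derived tensor product in (3) is the ordinary one.

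(b) The functor $E_i$ is restriction along $a\mapsto ia$. By (3), the functor $M\mapsto M\Delta(1,w)$ commutes with $E_i$. On $A$ itself, invertibility of $\rho_{ij}$ is the one-strand Mackey formula. The other claims follow from (a).

(c) Composition with $d_i$ gives
$$(yF_i')(a|w)=H(a,zi)\otimes_zy(z|w),$$
as one checks on standard objects. This proves exactness. By (K2), the cokernel of $(E_iy)F_i'\to E_i(yF_i')$ is $y[x]$. This identification commutes with the action of $c$ by (1).

We claim that the resulting map $E_i(yF_i')\to y[x]$ induces the stated isomorphism. It suffices to take $y'=(a|w)$. Both sides are then sums of the spaces $y(a\setminus r|w)[x]$, over the positions $r$ of the letter $i$ in $a$. On the left, use the diagram moving strand $r$ to the far right. On the right, use the diagram moving the leftmost strand to position $r'$. Their composite is $\sigma$ if $r=r'$, and lies in $N$ if $r>r'$. So the comparison matrix is unitriangular. ∎

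## 4. Associativity

In an $n$-fold product of copies of $A$ and $S$, let $p$ be the iterated standard object on the identity 1-morphisms. It depends on $n$ weights. Write $F^{(r)}$ for the right action on factor $r$. By (5), $F_ip$ has a filtration with successive quotients $pF_i^{(n)},\dots,pF_i^{(1)}$. We call this filtration, together with these identifications, the *flag*.

**Lemma 7.** *Let $Y=V_1\otimes(\cdots\otimes V_n)$, with each $V_r$ equal to $A$ or $S$. Assume the translates of $p$ by words acting on the right have no negative Ext. Let $G,G'$ be bimodule functors out of $Y$ with a common target, where $G$ is an equivalence. Let $\varphi:Gp\to G'p$ be an isomorphism.*

*Then $F_i\varphi$ respects the filtrations and induces scalar multiples $s_i^r\cdot\varphi F_i^{(r)}$ on their quotients. Moreover:*

(a) *An isomorphism $G\cong G'$ is determined by its value on $p$. If all $s_i^r=1$, then $\varphi$ extends to one.*

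(b) *Suppose that for some $r$ all $s^r_j$ are $1$. Then the scalars for the other factors do not change when the $r$-th weight moves along a nonzero $F_j1_\mu$.*

*Proof.* By right-linearity we may restrict both functors to $Y_n=A\otimes(\cdots\otimes A)$. By Lemma 6, $Y_n=D(\mathcal D_n)$, where $\mathcal D_n$ has objects $(a_1|\cdots|a_n)$. These embed by the maps $c$ in $F_{a_1\cdots a_n}p$, and every morphism of $\mathcal D_n$ is the restriction of a KLR morphism. Lemma 1 applies with $\mathcal G$ the category of modules finitely filtered by right translates of $p$.

Put $y^r=(\emptyset|\cdots|\emptyset|a_r|\cdots|a_n)$, a subobject of $F_{a_r}y^{r+1}$. It is filtered by standard objects whose first $r-1$ weights are those of $p$. In the standard pieces of the quotient, some of these weights are lower and none is higher. By Proposition 5 there are no maps from the former pieces to the latter.

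Inductively, $F_{a_1\cdots a_n}\varphi$ therefore restricts to an isomorphism on $(a_1|\cdots|a_n)$. This is the unique left-linear natural isomorphism extending $\varphi$. In particular it respects the filtrations, and the induced maps are scalars by (U3).

For a word $b$ acting on the right, compare $\varphi_{yb}$ with $\varphi_yb$. Their ratio is a left-linear natural automorphism, so it is determined by its value at $y=p$. It is multiplicative in $b$, and equals $s_i^r$ for $b=F_i^{(r)}$. This proves (a). The identity $F_i^{(r')}F_j^{(r)}=F_j^{(r)}F_i^{(r')}$ gives (b). ∎

**Proposition 8.** *There is a bimodule equivalence $(A\otimes A)\otimes A\to A\otimes(A\otimes A)$ preserving $p$ and its flags. The pentagon and triangle commute up to unique isomorphisms that are the identity on $p$.*

*Proof.* Work in the heart of $Y_3$. All four actions are right t-exact, and they keep objects filtered by right translates of $p$ in the heart. Let $(c^1,d^1)$ and $(c^2,d^2)$ be the outer and inner seams.

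Apply Lemma 3 to the actions $F$ and $F^{(3)}$. The resulting category $Z$ also has right actions $F^{(1)},F^{(2)}$, and it contains $p$ with crossing $c^1c^2$. The snake lemma gives
$$0\to pF_i^{(2)}\xrightarrow{\hat c}p_i\xrightarrow{\hat d}pF_i^{(1)}\to0.$$
If $q$ denotes the quotient maps of Lemma 3, then $\hat c\,d^2=q\,c^1$ and $\hat d\,q=d^1$.

This is a seam in $Z$:

* The map $\hat d$ respects crossings by (1) for the outer seam.
* The map $\hat c$ respects crossings by $\tau c^1_{ij}=c^1_{ji}\tau$ and (1) for the inner seam.
* The iterates are natural, since $\hat c_zd_z^2=qc_z^1$ and $\hat d_zq=d_z^1$, with $d_z^2$ and $q$ surjective.
* Relation (1) is a quotient of the same relation for the outer seam.

We obtain an equivariant functor $\mathcal S\to Z$.

Consider objects of $Z$ filtered by the $pF_a^{(1)}F_b^{(2)}$. Their crossings are injective, so $y\mapsto y_i$ is exact on them. By the displayed sequence, it preserves this class. Hence $\mathcal S\to Z\to Y_3$ kills the complexes defining $P$, and gives a right-linear functor $P\to Y_3$.

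By Lemma 3 this functor carries a seam, and that seam is exact. Lemma 1, applied in $\operatorname{Fun}_{A\boxtimes A}(P,Y_3)$, now gives a bimodule functor $\alpha:(A\otimes A)\otimes A\to Y_3$. It preserves $p$ and its flags.

Its mirror $\alpha'$ goes in the opposite direction and also preserves them. Lemma 7 gives $\alpha\alpha'\cong\mathrm{id}$, and the mirror of this is $\alpha'\alpha\cong\mathrm{id}$. Every edge of the pentagon and triangle preserves $p$ and its flags, so Lemma 7 applies again. ∎

## 5. The braiding

In this section $W=S$ and $Y=A\otimes W$. The letters $w,w'$ denote 1-morphisms of $\mathcal U_\Lambda$.

Put $T=\nabla(1,-):W\to Y$. It is right adjoint to the equivariant functor $(a|w)\mapsto F_aw$. Thus $Tw$ is the ordinary module with $(Tw)(a|-)=E_aw$, where $E_a$ is the right adjoint of $F_a$. We have $E_iT=TE_i$. The mates $\bar d_i:F_iT\to TF_i$ have natural iterates, and
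$$\bar d_i\,(F_i\pi)\,c_i=\pi.\tag{7}$$

By Lemma 6(b,c), if $\Phi y$ is concentrated in one first weight, then so is $\Phi(yF_i')$. Since $\pi F_a'$ is an isomorphism on that component,
$$\nabla(F_a,w)=(Tw)F_a'.$$
So $\nabla$ is linear in the first input. It is linear in the second because 1-morphisms of $\mathcal U$ have adjoints. Therefore $\nabla$ and $\pi$ commute with base change in both inputs.

By Lemma 6(b),
$$\operatorname{Hom}((i|w'),F_jTw)=\operatorname{Hom}(w',B_{ij}w).$$
Under this identification, precomposition with $c_i$ is $\rho_{ij}$ for $W$.

Since $\rho_{jj}$ is invertible on $Y$, every $f:F_jy\to F_jy'$ with $y$ compact has a series $\gamma(f)\in\operatorname{Hom}(y,y')((t^{-1}))$. Explicitly,
$$\gamma(x^nF_jg)=t^ng,\qquad \gamma((F_jg)\tau(F_jh))=g(t-x)^{-1}h.$$
This agrees with $\gamma$ for $W$ under the identification above. Thus (U1) provides a map
$$\kappa_j:F_j\Delta(1,w)\to F_jTw,\qquad \kappa_jc_j=0,\qquad\gamma(\kappa_j)=O_j(t)\pi.$$
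It commutes with $x$, because $x\kappa_j$ and $\kappa_jx$ both kill $c_j$ and have the same series.

**Lemma 9.** *As maps $F_j\Delta(1,F_iw)\to F_jTF_iw$,*
$$(F_j\bar d_i)\,\tau\,(F_i\kappa_j)\,\tau\,(F_jc_i)=\kappa_j.\tag{8}$$

*Proof.* We first show that for every $f:F_jy\to F_jy'$,
$$\gamma(\tau(F_if)\tau)=\Omega_{ji}(t,x)\,F_i\gamma(f)+\delta_{ij}(t-x)^{-1}f(t-x)^{-1}.$$
By naturality it suffices to take $f=x^n$ or $f=\tau$, so this is an identity in $\mathcal F$.

Use the faithful polynomial representation. There $\gamma(f)$ is the sum of the terms of $f$ whose permutation fixes the first strand, with $x_1=t$. Write $\tau=\zeta s_1+\delta_{ij}(x_1-x_2)^{-1}$, where $s_1$ is the transposition and $\zeta$ is a rational function. Of the four terms of $\tau(F_if)\tau$, the two mixed terms move the first strand. The other two give the formula.

Let $g$ be the left side of (8). Then $gc_j=0$, since $\tau c_{ji}=c_{ij}\tau$ and $\kappa_jc_j=0$. In $\gamma(g)$ the second term of the formula vanishes, again because $\kappa_jc_j=0$. By (7),
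$$\gamma(g)=\Omega_{ji}(t,x)\,(F_iO_j(t))\,\pi.$$
If $w$ has weight $\mu$, the leading term is $\chi_j(\mu-\alpha_i)\,t^{\langle h_j,\mu-\alpha_i\rangle}\pi$. The uniqueness in (U1) gives $g=\kappa_j$. ∎

**Proposition 10.** *There are exact sequences*
$$0\to(Tw)F_j'\xrightarrow{\bar c_j}F_jTw\xrightarrow{\bar d_j}TF_jw\to0,\qquad \bar c_j(\pi F_j')d_j=\kappa_j.\tag{9}$$
*They form a seam on $T$, with the two right actions exchanged.*

*Proof. Exactness.* Define $\Phi_a$ by $\operatorname{Hom}(w',\Phi_ay)=\operatorname{Hom}(\Delta(F_a,w'),y)$, and put $\phi_a=\Phi_aF_jT$. Then $\phi_\emptyset=F_j$. By (6) there are triangles
$$\Phi_{ia}\to\Phi_aE_i\to E_i\Phi_a.$$
Taking $a=\emptyset$ gives $\phi_i=\ker\rho_{ij}=\delta_{ij}1[x]$. Its generator is the map $\bar\kappa$ with $\bar\kappa d_j=\kappa_j$.

For $a\neq\emptyset$ we have $\Phi_aT=0$. Lemma 6(b) then gives triangles
$$\phi_{ia}\to\phi_aE_i\to E_i\phi_a.$$
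For $a=j$, the second arrow is the mate of
$$F_i\phi_j\to\phi_jF_i,\qquad g\mapsto(F_j\bar d_i)\,\tau\,(F_ig)(c_iF_j').$$
By (1) and (8), this sends $\bar\kappa x^n$ to $\bar\kappa x^n$. So it is the identity of $F_i[x]$, and its mate is the identity of $E_i[x]$. Hence $\phi_a=0$ for words of length two, and inductively for all longer words. The costandard filtration of $F_jTw$ is therefore (9). The map $\bar c_j$ commutes with $x$ because $\kappa_j$ does.

*Relation (1).* We compare two maps $F_i(Tw)F_j'\to F_jTF_iw$. By the preceding calculation and (7), both become $\bar\kappa$ after precomposition with $(F_i\pi F_j')(c_iF_j')$. The cone of this last map has $\Phi_a=0$ for words of length at most one. The target has $\Phi_a=0$ for longer words. So precomposition is bijective, and the two maps agree.

*Naturality for $\tau$.* Take $w=1_\mu$. Proposition 5, (U3) and the grading give $\tau\bar c_{ij}=r_\mu\,\bar c_{ji}\tau$ for some scalar $r_\mu$.

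If $\mu$ is top, then $\pi$ is invertible and $\kappa_i=O_i(x)$ is a polynomial. So $\bar c_{ij}d_{ij}=O_i(x_1)O_j(x_2)$. This commutes with $\tau$, and hence $r_\mu=1$.

Next, (2) expresses $\bar c_{ij}$ at $F_kw$ through $\bar c_{ij}$ at $w$ and $\sigma_{k,ij}$. The map $\sigma_{k,ij}$ commutes with $\tau$ up to the braid error, which contributes zero because $\bar d\,x^n\bar c=0$. Thus $r_\mu=1$ implies $r_{\mu-\alpha_k}=1$ whenever $F_k1_\mu\neq0$. So $r_\mu=1$ always. ∎

Regrading $T$ by $(\lambda,\mu)$ gives $\bar d_i$ degree $0$ and $\bar c_i$ degree $(\alpha_i,\mu)$, as required. All translates of $T$ lie in the heart of $Y$. Lemma 1 therefore gives a bimodule functor
$$R:S\otimes A\to A\otimes S,\qquad R\Delta(w,v)=\nabla(v,w).$$

**Proposition 11.** *$R$ is an equivalence.*

*Proof.* The module $Tw$ has a finite filtration by objects $\Delta(M)$, where $M\in A\boxtimes W$ takes the compact values $E_aw$. By (K3), each $M$ is compact. So $R$ sends the compact generators $\Delta(w,F_a)$ to compact generators $(Tw)F_a'$. It remains to prove full faithfulness.

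We first show that $\operatorname{Hom}(Tw',F_iTw)=0$. By Lemma 6(c) and the Koszul resolution for $\Bbbk[x]$,
$$\operatorname{Hom}(Tw',(Tw)F_i')[1]=\operatorname{Hom}_{\Bbbk[x]}(E_iw',w[x])[1]=\operatorname{Hom}(E_iw',w).$$
Applying $\Phi_\emptyset E_i$ to (9) gives the extension of $\Bbbk[x]$-modules
$$0\to w[x]\xrightarrow{\kappa_i}B_{ii}w\to E_iF_iw\to0.$$
By (U2), its class is a nonzero multiple of $\varepsilon'$. So the connecting map of (9),
$$\operatorname{Hom}(w',F_iw)\to\operatorname{Hom}(E_iw',w),$$
is a nonzero multiple of the adjunction isomorphism. This proves the vanishing.

By Lemma 6(c) and $E_jT=TE_j$, the objects right orthogonal to all $Tw'$ are stable under $F_j'$. Hence $\operatorname{Hom}(Tw',F_i(Tw)F_b')=0$ for all $b$. By (9), $\operatorname{Hom}(Tw',F_aTw)=0$ for $a\neq\emptyset$.

In $S\otimes A$, the mirror of (3) likewise gives $\operatorname{Hom}(\Delta(w',1),F_a\Delta(w,1))=0$ for $a\ne\emptyset$. For $a=\emptyset$, both spaces are $\operatorname{Hom}(w',w)$. Thus $R$ induces isomorphisms on $\operatorname{Hom}(\Delta(w',1),-)$.

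Finally, consider the right adjoint of right multiplication by $F_i$ on the factor $A$. It acts on $\Delta(w,M)$ by restricting $M$: this holds in $D(\mathcal D)$, is linear in the first input, and so survives base change. It acts on $\nabla(M,w)$ in the same way, because $\Psi$ is linear. So $R$ commutes with this adjoint, and induces isomorphisms on every $\operatorname{Hom}(\Delta(w',F_b),-)$. ∎

By base change, $W\otimes V\simeq V\otimes W$ for every $S$-module $W$ and every $A$-module $V$.

## 6. The action of $\mathcal U$ on a tensor product

**Proposition 12.** *The maps defining $\mathcal U$ are invertible on $S\otimes S$. On costandard objects, $O_i=O_i'O_i''$.*

*Proof.* Fix $w=1_\mu\in S$. Let $V$ be $A$ or $S$, let $v\in V$ be a sum of words, and put $\xi=v\boxtimes w$. Apply $\Phi$ to $\rho_{ij}:B_{ij}\nabla\xi\to E_iF_j\nabla\xi$, and split the result by the height of the first weight. By (6) and (9), we get three maps of projective modules:
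$$\rho^-:F_j'E_i''\xi\to E_i''F_j'\xi,\qquad \rho^+:F_j''E_i'\xi\to E_i'F_j''\xi,\qquad\rho^0:M\to M'.$$
Here
$$0\to B_{ij}''\xi\to M\to F_j'E_i'\xi\to0,\qquad 0\to E_i'F_j'\xi\to M'\to E_i''F_j''\xi\to0.$$

The composite $B''_{ij}\xi\to E_i''F_j''\xi$ is $\rho_{ij}''$, since $\bar d$ has natural iterates and $\nabla E_i''\to E_i\nabla$ is its mate. Let $K$ be the kernel of $M\to E_i''F_j''\xi$. Then
$$0\to\delta_{ij}\,\xi[x]\kappa_i''\to K\to F_j'E_i'\xi\to0,$$
and $\rho^0$ has the same kernel and cokernel as its restriction $\rho^K:K\to E_i'F_j'\xi$.

For $V=A$, all these maps are invertible by Lemma 6(b). We transfer this to $V=S$ by naturality. Everything above is natural in $v$ and, through mates, for equivariant functors $A\to V$. We use the following form of the Yoneda lemma.

* A natural map out of $F_av$ is freely determined by its value at $(V,v)=(A,1)$.
* A natural map out of $F_aE_iv$ is freely determined by its restriction along $F_a\eta$ at $(A,F_i)$. To recover it, use the functor $1\mapsto E_iv$ and the counit $F_iE_iv\to v$.

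It follows that $\rho^-$ is always invertible. The map $\rho^+$ is multiplication by an element of $\operatorname{End}(F_j1_\mu)[x]$. The case $V=A$ shows that this element is a unit.

Let $\theta:B_{ij}'\xi\to K$ be the natural map that equals $(\rho^K)^{-1}\rho'_{ij}$ for $V=A$. By uniqueness, $\rho^K\theta=\rho_{ij}'$ always, and $\theta$ commutes with $x$.

When $i=j$, evaluation at $(A,1)$ shows that $\theta$ sends $1\in\xi[x]$ to $u\kappa_i''$ for some $u\in\Bbbk^\times$. On the quotient $F_j'E_i'\xi$, the map $\theta$ is multiplication by an element of $\operatorname{End}(1_\mu)[x_1,x_2]$. This is again a unit, by the case $V=A$. So $\theta$ is invertible.

Now let $V=S$. We have shown that the fibre of $\rho_{ij}$ on $\nabla\xi$ is $\delta_{ij}\nabla\xi[x]$, generated by $\theta\kappa_i'$. It remains to compute $\gamma$ on this fibre.

The map $\gamma\theta-uO_i''\gamma'$ vanishes on $\xi[x]$, so it factors through $F_i'E_i'\xi$. By naturality it is given by a series $f\in\operatorname{End}(1_\mu)[x]((t^{-1}))$. Linearity in $x$ gives $(t-x)f=0$, so $f=0$. Therefore
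$$\gamma\theta\kappa_i'=u\,O_i'O_i''.$$
This series has an invertible leading coefficient at the required power of $t$. So $(\rho_{ii},\gamma_{\ge\ell})$ is invertible on the generators $\nabla\xi$. Since $\chi_i$ is a character, $O_i=O_i'O_i''$. ∎

Call an $A$-module *tame* if it has a class of compact generators without negative Ext that is closed under extensions, grading shifts and the $F_i$. For an $S$-module we also require closure under the $E_i$. The modules $A$, $A\otimes A$ and $S$ are tame.

**Lemma 13.** *Let $V$ be a tame $S$-module and $W$ a tame $A$-module. Then $V\otimes W$ is a tame $A$-module, with generators the iterated extensions of the $\Delta(v,w)$ for generators $v,w$. If $W$ is a tame $S$-module, this class is also stable under the $E_i$.*

*Proof.* By Proposition 11,
$$\operatorname{Hom}(\Delta(v',w'),\Delta(v,w))=\operatorname{Hom}(\nabla(w',v'),\nabla(w,v)).$$
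The object $\nabla(w',v')$ is a base change of the ordinary module $T1$, which is a colimit of representables. So it is built, by colimits and extensions, from objects $\Delta(w'',v'')$ with $w'',v''$ generators. The complex
$$\operatorname{Hom}(\Delta(w'',v''),\nabla(w,v))=\operatorname{Hom}(w'',w)\otimes\operatorname{Hom}(v'',v)$$
has no negative cohomology. This proves the vanishing of negative Ext.

Stability under $F_i$ follows from (5). Transporting (6) through $R$ gives
$$\Delta(E_iv,w)\to E_i\Delta(v,w)\to\Delta(v,E_iw),$$
which proves the last claim. ∎

By Lemmas 1, 2 and 13 and Proposition 12, $S_\Lambda\otimes S_\Lambda$ is an $(S_{\Lambda+\Lambda},S_\Lambda^{\boxtimes2})$-bimodule. This defines $\otimes$ on $2\mathrm{Rep}(\mathfrak g)$.

All iterated products of copies of $S$ are tame, so Lemma 2 applies to them too. Hence the associator, the unit equivalences, the braiding, and all isomorphisms between their composites are $\mathcal U$-equivariant in a unique way. Parts (1) and (2) of the Theorem follow by base change.

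## 7. Coherence

**Proposition 14.** *Both hexagons commute, up to unique isomorphisms compatible with the maps $\pi$.*

*Proof.* By base change it suffices to consider
$$S\otimes A\otimes A\to A\otimes A\otimes S\qquad\text{and}\qquad S\otimes S\otimes A\to A\otimes S\otimes S.$$
In each case let $G$ be the single braiding and $G'$ the composite of two. The sources are tame, so Lemma 7 applies. Composing the maps $\pi$ gives $\pi:p\to Gp$ and $\pi':p\to G'p$.

Let $J$ be the localizing subcategory generated by the images of the right actions $F_i$ on the factors $A$. In the source, $p\in J^\perp$ by Proposition 5. The equivalences $G,G'$ preserve $J$ and $J^\perp$, and the cones of $\pi,\pi'$ lie in $J$. So both maps exhibit the localization of $p$ into $J^\perp$. There is thus a unique isomorphism $\varphi:Gp\to G'p$ with $\varphi\pi=\pi'$. We must show that its scalars $s_i^r$ are $1$.

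Say that a map $F_ip\to F_iGp$ *matches* factor $r$ if it respects the two steps of the flags adjacent to the $r$-th quotient, and induces $\pi F_i^{(r)}$ on that quotient. Matching is compatible with composition. For one braiding of an $S$-module $W$ past $V$, inside any larger product, we have two facts.

* By (7), $F_i\pi$ matches every factor outside $V$.
* If $w\in W$ is killed by all $E_j$, then $\kappa_i=O_i(x)F_i\pi$ with $O_i$ a polynomial. By (9), this map matches every factor inside $V$.

The first fact shows that $F_i\pi$ and $F_i\pi'$ match the factors $S$. Since $\pi F_i^{(r)}$ is nonzero whenever its source is, $s_i^r=1$ for these factors.

Suppose now that the weights of the factors $S$ are top. By the second fact, the factors $A$ are matched by $F_i\pi$ and $F_i\pi'$ multiplied by one and the same polynomial. In the second hexagon this uses $O_i=O_i'O_i''$. So the remaining scalars are $1$ at top weights. By Lemma 7(b) they are $1$ everywhere, and Lemma 7(a) finishes the proof. ∎

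**Construction of the $\mathbb E_2$-structure.** By Morita theory [Lu, §4.8], the multilinear operations on the system $\{\mathrm{Mod}(S_\Lambda)\}$ form an ∞-operad with
$$\mathcal O(n)=\lim_\Lambda\operatorname{colim}_{\Lambda'}\mathrm{Bimod}(S_{\Lambda'},S_\Lambda^{\boxtimes n})^{\simeq}.$$
These operations are linear over stable categories, so they respect the 2-categorical structure. We need a map of operads $\mathbb E_2\to\mathcal O$.

Let $\Lambda$ run through a cofinal sequence. The seam (9) commutes with base change in $\Lambda$. So do the isomorphisms of Propositions 8 and 14, by their uniqueness. Thus $\mathcal O$ contains a unit, a product, and paths satisfying the triangle, pentagon and hexagon identities up to homotopy.

Consider the components of $\mathcal O(n)$ containing the iterated products. By Lemmas 1, 2 and 13, their homotopy groups vanish above degree two.

An element of $\pi_2$ is a compatible family of automorphisms of the identity bimodule functor. By Lemma 7(a) and (U3), it is given for each $\Lambda$ by scalars $u(\lambda_1,\dots,\lambda_n)$, its values on $p$. By right-linearity, these do not change along a nonzero $F_j1_\mu$. So they are determined by their values at top weights.

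We remove $\pi_2$ by adding a marking. Let $\mathcal H$ be the space of triples $(V,\lambda,v)$ such that:

* $V\in2\mathrm{Rep}(\mathfrak g)$ has all weights at most $\lambda$;
* $v$ is a compact object without negative self-Ext in $V_\lambda$, with the grading forgotten.

The fibres of $\mathcal H\to2\mathrm{Rep}(\mathfrak g)^\simeq$ are 1-types. Let $\widetilde{\mathcal O}$ be the operad of operations in $\mathcal O$ together with a lift to a map $\mathcal H^n\to\mathcal H$. The fibres of $\widetilde{\mathcal O}\to\mathcal O$ are again 1-types.

All our data lift to $\widetilde{\mathcal O}$. The unit lifts using $\Bbbk\in\mathbf1$, and the product using $\Delta(v,w)$. The associator and unit equivalences preserve these objects. The braiding lifts using $\pi$, which is invertible in the highest weight. The triangle, pentagon and hexagon homotopies lift because of the normalizations in Propositions 8 and 14.

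At an iterated product, $\pi_2\widetilde{\mathcal O}(n)$ consists of the elements of $\pi_2\mathcal O(n)$ that act trivially on all marked objects. For top weights $\lambda_r$, the triples $(S1_{\lambda_r},\lambda_r,1_{\lambda_r})$ lie in $\mathcal H$, and they detect $u(\lambda_1,\dots,\lambda_n)$. So this group is trivial. The relevant components of $\widetilde{\mathcal O}$ therefore form an operad of 1-types.

In such an operad, an $\mathbb E_2$-structure is exactly a unit, a product, and associativity, unit and braiding paths satisfying the triangle, pentagon and hexagons. This is the coherence theorem for braided monoidal categories ([JS], [Lu, Example 5.1.2.4]). We obtain
$$\mathbb E_2\to\widetilde{\mathcal O}\to\mathcal O.\qquad∎$$

## 8. Products of simple 2-representations

It remains to prove part (3). Each $L(\lambda)$ is a 2-representation by [KK, W]. Write $Y=L(\lambda_1)\otimes Y'$. By induction, assume that $Y'$ is the derived category of a finite-dimensional algebra and that $E_i,F_i$ preserve its projectives. Let $v_0\in L(\lambda_1)$ be the highest weight object.

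Consider the objects $F_a\Delta(v_0,y)$ with $y$ finitely generated projective. By (5), they are compact generators of $Y$, and they are filtered by objects $\Delta(v,y')$ with $v,y'$ projective.

For any finite-dimensional modules $v,y'$, the object $E_a\Delta(v,y')$ is filtered by standard objects on finite-dimensional modules. Since $v_0$ has maximal weight, Proposition 5 shows that
$$\operatorname{Hom}(F_a\Delta(v_0,y),\Delta(v,y'))=\operatorname{Hom}(\Delta(v_0,y),E_a\Delta(v,y'))$$
is finite-dimensional and concentrated in degree zero.

Hence these generators are the projectives of a finite-dimensional algebra whose derived category is $Y$, and $\Delta$ is t-exact. The $F_i$ preserve projectives. So do the $E_i$, by the relations of $\mathcal U$ and the identity $E_i\Delta(v_0,y)=\Delta(v_0,E_iy)$. This completes the induction. Both functors are exact, since they are biadjoint.

The $n$-fold functor $\Delta$ is therefore t-exact, and the projectives are filtered by its values on projectives. So the t-structure is the one glued from the pieces
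$$L(\lambda_1)_{\nu_1}\boxtimes\cdots\boxtimes L(\lambda_n)_{\nu_n},$$
and its heart is standardly stratified with standardization functor $\Delta$.

Proposition 5, applied to each bracketing, shows that the pieces are ordered by the partial sums $\nu_1+\dots+\nu_r$. The triangles in part (1) give the required filtrations of $E_i\Delta$ and $F_i\Delta$. These are the axioms of [LW, Definition 3.2], with the factors reversed. The equivalences now follow from the uniqueness theorem [LW, Theorem 6.1], together with [SS] in type A. ∎
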